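\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\GG}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\e}{\epsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\head}[1]{\bigskip\noindent{\large #1}\par\nopagebreak\medskip}
\newcommand{\lab}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\title[THE LEVI PROBLEM]{THE LEVI PROBLEM ON ALMOST COMPLEX\\ AND CALIBRATED MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
\begin{quote}
We solve the Levi problem on almost complex manifolds. Let $(X,J)$ have a smooth strictly $J$-plurisubharmonic exhaustion, and let $\Om$ be an open subset of $X$ or an unramified domain over $X$. If $\Om$ is locally pseudoconvex, or satisfies the continuity principle for $J$-holomorphic discs, then $\Om$ has such an exhaustion too. No regularity of the boundary is assumed.

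The proof applies to the plurisubharmonic functions defined by a family $\GG$ of tangent planes whenever each rank-one direction in the Grassmannian makes an angle of at most $45^\circ$ with $\GG$. This solves the Levi problem in special Lagrangian, associative, coassociative and Cayley geometry. In quaternionic geometry the angle is $60^\circ$. There the answer is positive on hyperk\"ahler manifolds, but we give a quaternion-K\"ahler counterexample.
\end{quote}

\medskip
\centerline{\bf Table of Contents}
\smallskip
\noindent 1. Introduction.\\
2. Geometric Plurisubharmonicity and the Angle Invariant.\\
3. Oka's Lemma for General Geometries.\\
4. The Levi Problem for General Geometries.\\
5. The Levi Problem on Almost Complex Manifolds.\\
6. The Levi Problem on Calibrated Manifolds.\\
7. A Counterexample in Quaternion-K\"ahler Geometry.\\
Appendix A. Smooth Approximation.

\head{1. Introduction.}

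An almost complex manifold $(X,J)$ usually has no non-constant holomorphic functions, even locally, but locally it always has many $J$-plurisubharmonic ones. For smooth $u$ the condition is $i\partial\bar\partial u\ge0$. It extends to upper semi-continuous functions by testing on $J$-holomorphic discs or in the viscosity sense, and the two extensions agree \cite{AC}. As in \cite{HLP}, we call $X$ {\bf $J$-pseudoconvex} if it has a smooth exhaustion $\psi$ with $i\partial\bar\partial\psi>0$. These manifolds take the place of Stein manifolds. For instance, Harvey, Lawson and Pli\'s \cite{HLP} proved that on them every $J$-plurisubharmonic function is a decreasing limit of smooth ones.

One then wants to know how to recognize them. In several complex variables this is the Levi problem, and the answer is that pseudoconvexity of a domain is a local property which can be detected by holomorphic discs. Our first result (proved in \S5) says that neither fact depends on integrability.

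\lab{THEOREM 5.1. (The Almost Complex Levi Problem).} {\sl Let $(X,J)$ be $J$-pseudoconvex, of complex dimension at least $2$. Let $\Om$ be an open subset of $X$, or more generally a domain over $X$. The following are equivalent.

(1) $\Om$ is $J$-pseudoconvex.

(2) $\Om$ is locally pseudoconvex.

(3) $\Om$ is Levi convex.

(4) $\Om$ satisfies the continuity principle for $J$-holomorphic discs.}

\medskip
Condition (3) is the viscosity form of the usual inequality on the Levi form, and it makes sense for any boundary (Definition 2.7). It follows that $J$-pseudoconvexity passes to covering spaces, to increasing unions of open subsets, and to complements of almost complex hypersurfaces (Corollaries 4.2 and 5.2). The approximation theorem of \cite{HLP} therefore holds on all of these.

For integrable $J$ the theorem is due to Oka \cite{Oka} when $X=\mathbb C^m$, and to Docquier and Grauert \cite{DG} when $X$ is Stein. Their proofs use translations or an embedding in $\mathbb C^N$, and neither is available here. Differential-geometric proofs on K\"ahler manifolds were given by Takeuchi \cite{Ta}, Elencwajg \cite{El} and Greene and Wu \cite{GW}. For non-integrable $J$, the closest result known to us is that of Diederich and Sukhov \cite{DS}, who treat relatively compact domains with smooth boundary. A smooth boundary contributes a large positive term to the Levi form of $-\log d$, where $d$ is the boundary distance. For general domains this term is absent.

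Harvey and Lawson attached plurisubharmonic functions to any calibration, and to any family $\GG$ of tangent planes, and they raised the Levi problem in that setting \cite{Pot,GP}. They observed that it fails for some degenerate families, and they solved it for the family of all $p$-planes in $\R^n$ \cite{pC}. We deduce Theorem 5.1 from a general result (Theorem 4.1) in which the hypothesis on $\GG$ is a single inequality $\kappa\ge\frac12$. Here $\kappa$ is the squared cosine of the angle mentioned in the abstract. The same result gives the following.

\lab{THEOREM 6.1. (The Calibrated Levi Problem).} {\sl Let $\GG$ be the family of special Lagrangian planes of a Calabi--Yau manifold $X$, of associative or coassociative planes of a $G_2$-manifold $X$, or of Cayley planes of a ${\rm Spin}(7)$-manifold $X$. Suppose $X$ is pseudoconvex for $\GG$. For an open set $\Om\subset X$ it is equivalent to be pseudoconvex, to be locally pseudoconvex, to be Levi convex, and to satisfy the continuity principle for calibrated discs.}

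\medskip
Quaternionic geometry has $\kappa=\frac14$, and here curvature matters. The Levi problem has a positive solution on hyperk\"ahler manifolds (Corollary 6.2) and a negative one on a certain quaternion-K\"ahler manifold (Theorem 7.1). So the question is decided for the standard calibration of each special holonomy group in Berger's list. We do not claim that $\kappa\ge\frac12$ is necessary for every family $\GG$.

\lab{Remark.} The proof compares a plane at an interior point with a plane tangent to the boundary at the nearest boundary point. Tilting the first into the second produces an error in the Hessian of $-\log d$ which is quadratic in the gradient, with coefficient $\kappa^{-1}-2$. Torsion and curvature produce only linear errors, and a weight can absorb these on any compact set. We use the second variation of arc length as in \cite{Ta,El,GW}, the doubling of variables from viscosity theory \cite{IL}, and a weight in the manner of Diederich and Forn\ae ss \cite{DF}. The passage to unbounded and non-schlicht domains follows the classical pattern of \cite{Oka,DG}.

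\head{2. Geometric Plurisubharmonicity and the Angle Invariant.}

Fix $1\le p<n$ and a compact smooth submanifold $\GG_0$ of the Grassmannian of unoriented $p$-planes in $\R^n$. We write $P_W$ for orthogonal projection onto $W$. Manifolds are second countable but need not be connected.

\lab{Definition 2.1.} A {\bf geometry} modelled on $\GG_0$ consists of a riemannian $n$-manifold $X$, a set $\GG$ of tangent $p$-planes, and a smooth map $b$ with $b(W)\in T_xX$ for $W\in\GG_x$. We require that, in suitable smooth local orthonormal frames, every fibre $\GG_x$ equals $\GG_0$. For smooth $f$ and $W\in\GG$ put
\[
L_Wf=\tr_W\Hess f+\langle b(W),\nabla f\rangle .
\]
Unless otherwise stated, $b=0$.

\medskip
A {\bf test function} for a continuous function $u$ at $x$ is a smooth $f$ with $f\ge u$ near $x$ and $f(x)=u(x)$. We call $u$ {\bf plurisubharmonic} (psh) if $L_Wf\ge0$ for all $x$, all such $f$, and all $W\in\GG_x$. It is {\bf strictly} psh if locally $L_Wf\ge c$ for some $c>0$. The manifold is {\bf pseudoconvex} if it has a smooth strictly psh exhaustion. (This is called strict $\GG$-convexity in \cite{GP}.)

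The maximum of two psh functions is psh, and so is the sum of a psh function and a smooth one. For smooth $\chi$,
\[
L_W\chi(f)=\chi'(f)L_Wf+\chi''(f)|P_W\nabla f|^2. \tag{2.1}
\]
The function $\dist(\cdot,y)^2$ is strictly psh near $y$. Continuous strictly psh functions can be smoothed (Theorem A.1).

The tangent space of the Grassmannian at $W$ is $\Hom(W,W^\perp)$, with the Hilbert--Schmidt norm. For $e\in W^\perp$ and $\xi\in W$, let $e\otimes\xi$ be the map $v\mapsto\langle v,\xi\rangle e$.

\lab{Definition 2.2.} The {\bf angle invariant} of $\GG_0$ is
\[
\kappa=\min\,\bigl|\pr_{T_W\GG_0}(e\otimes\xi)\bigr|^2,
\]
where the minimum is over $W\in\GG_0$ and unit vectors $\xi\in W$, $e\in W^\perp$.

\lab{Proposition 2.3.} {\sl The invariant has the following values.}
\[
\begin{array}{l|c}
\text{all $p$-planes}&1\\
\text{Cayley planes in }\R^8&3/4\\
\text{associative or coassociative planes in }\R^7&2/3\\
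\text{complex $k$-planes in }\mathbb C^m&1/2\\
\text{Lagrangian or special Lagrangian planes in }\mathbb C^m,\ m\ge2&1/2\\
\text{quaternionic $k$-planes in }\HH^m&1/4
\end{array}
\]

\lab{Proof.} Except in the Lagrangian cases, the stabilizer of $W$ in the symmetry group of $\GG_0$ is transitive on pairs $(\xi,e)$ of unit vectors. For the exceptional geometries this is visible from \cite[Ch.~IV]{Cal}. The stabilizer acts on ${\rm Im}\,\HH\oplus\HH$ by $(x,y)\mapsto(q_1x\bar q_1,q_2y\bar q_1)$, and on $\HH\oplus\HH$ by $(x,y)\mapsto(q_3x\bar q_1,q_2y\bar q_1)$, where the $q_i$ are unit quaternions. Hence
\[
|\pr_{T_W\GG_0}(e\otimes\xi)|^2=\kappa\,|e|^2|\xi|^2\quad\text{for all }e,\xi. \tag{2.2}
\]
Summing over orthonormal bases gives $\kappa=\dim\GG_0/(p(n-p))$. The associative and coassociative Grassmannians have dimension $8$, and the Cayley Grassmannian has dimension $12$.

In the Lagrangian cases identify $W^\perp=JW$ with $W$, and put $c=\langle e,\xi\rangle$. The tangent space consists of the symmetric, respectively trace-free symmetric, matrices. The squared norm of the projection is $\frac12(1+c^2)$, respectively $\frac12(1+c^2)-c^2/m$. Both have minimum $\frac12$. \qed

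\medskip
{\sl From now on we assume $\kappa>0$.} For frames $v=(v_1,\dots,v_p)$ we write $\|v\|^2=\sum|v_i|^2$.

\lab{Lemma 2.4. (Tilting).} {\sl There are $\theta_0,C>0$ with the following property. Let $W\in\GG_0$ have orthonormal basis $v$, and let $e$ be a unit vector with $\theta=|P_We|\le\theta_0$. Then some $W'\in\GG_0$ perpendicular to $e$ has an orthonormal basis $v'$ with}
\[
\|v'-v\|\le\kappa^{-1/2}\theta+C\theta^2 .
\]

\lab{Proof.} Put $T=T_W\GG_0$. Near $W$, the planes of $\GG_0$ are the graphs of the maps $S+q(S)$, with $S\in T$ small, where $q$ is smooth and $q(0)=0$, $Dq(0)=0$. All bounds are uniform in $W$ by compactness. Write $e=P_We+\sqrt{1-\theta^2}\,e_0$ with $e_0\in W^\perp$. The graph is perpendicular to $e$ exactly when
\[
(S+q(S))^te_0=\xi,\qquad\text{where }\xi=-P_We/\sqrt{1-\theta^2}.
\]
The map $T\to W$, $S\mapsto S^te_0$, has adjoint $\eta\mapsto\pr_T(e_0\otimes\eta)$. So it has a right inverse $Q$ of norm at most $\kappa^{-1/2}$. By the contraction principle, $\eta+q(Q\eta)^te_0=\xi$ has a solution with $|\eta|\le\theta+C\theta^2$. Take $S=Q\eta$. The graph has an orthonormal basis $v_i'=v_i+Sv_i+O(|S|^2)$. \qed

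\lab{Definition 2.5.} A smooth function $\vf$ is {\bf Levi convex at $x$} if $\nabla\vf(x)\ne0$ and $L_W\vf\ge0$ for all $W\in\GG_x$ perpendicular to $\nabla\vf(x)$.

\lab{Lemma 2.6.} {\sl Suppose $\nabla\vf(x)\neq0$. Then $\vf$ is Levi convex at $x$ in each of the following cases.

(a) $\vf$ is Levi convex at a sequence of points tending to $x$.

(b) $x$ is a local minimum of $\vf$ on $\{f\ge c\}$, where $f$ is smooth and psh, and $c$ is a regular value of $f$.}

\lab{Proof.} (a) By Lemma 2.4, each $W\in\GG_x$ perpendicular to $\nabla\vf(x)$ is a limit of such planes at the points of the sequence.

(b) Since $\nabla\vf(x)\ne0$, we have $f(x)=c$. The Lagrange conditions give $\nabla\vf=\lambda\nabla f$ with $\lambda>0$, and $\Hess(\vf-\lambda f)\ge0$ on $\nabla\vf(x)^\perp$. So $L_W\vf\ge\lambda L_Wf\ge0$ for $W$ in this hyperplane. \qed

\lab{Definition 2.7.} A {\bf domain over $X$} is a manifold $\Om$ with a local diffeomorphism $\pi:\Om\to X$. It carries the pulled-back geometry. It is {\bf locally pseudoconvex} if each point of $X$ has a neighborhood $U$ such that $\pi^{-1}(U)$ has a continuous psh exhaustion.

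An {\bf inner barrier} for $\Om$ at $y\in X$ is a pair $(\vf,s)$ of the following kind. The function $\vf$ is smooth near $y$, with $\vf(y)=0$ and $\nabla\vf(y)\ne0$. The map $s$ is a continuous section of $\pi$ over $\{\vf<0\}$, and $s(x)$ leaves every compact subset of $\Om$ as $x\to y$. We call $\Om$ {\bf Levi convex} if $\vf$ is Levi convex at $y$ for every inner barrier.

\medskip
For an open subset of $X$, an inner barrier is just a smooth domain $\{\vf<0\}\subset\Om$ which touches $\partial\Om$ at $y$.

\head{3. Oka's Lemma for General Geometries.}

For $x\in\Om$, let $d(x)\in(0,\infty]$ be the supremum of the numbers $r$ such that all unit speed geodesics of $\Om$ from $x$ are defined on $[0,r)$. By the Hopf--Rinow argument, $d(x)$ is the distance from $x$ to the points added in the metric completion of $\Om$, and closed balls about $x$ of smaller radius are compact. In particular $d$ is $1$-Lipschitz where it is finite. Put
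\[
\beta=\max\{0,\ \kappa^{-1}-2\}.
\]
We shall sometimes impose the following curvature condition.

\medskip
\noindent{\bf (C)} \ $b=0$, the family $\GG$ is invariant under parallel transport, and $\sum_i\langle R(v_i,e)e,v_i\rangle\ge0$ whenever $v$ is an orthonormal basis of some $W\in\GG$ and $e\perp W$.

\lab{THEOREM 3.1. (The Basic Inequality).} {\sl For each compact $X_0\subset X$ there are $A,C\ge0$ and $0<d_0\le1$ with the following property. Let $\Om$ be a Levi convex domain over $X$, let $x_0\in\pi^{-1}(X_0)$, and suppose $\delta=d(x_0)<d_0$. Let $f$ be a test function for $-\log d$ at $x_0$, let $W\in\GG_{x_0}$, and put $t=|P_W\nabla f|$. Then $\delta t\le1$ and
\[
L_Wf\ \ge\ -\beta t^2-A(1+t)-C\delta(1+t)^3. \tag{3.1}
\]
Under condition (C) one can take $A=0$.}

\lab{COROLLARY 3.2. (Oka's Lemma).} {\sl Suppose $\Psi$ is smooth near $X_0$ and
\[
L_W\Psi\ >\ \beta|P_W\nabla\Psi|^2+A(1+|P_W\nabla\Psi|)\quad\text{for all }W\in\GG\text{ over }X_0. \tag{3.2}
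\]
Then there are $\mu,d_1>0$ such that, for every Levi convex $\Om$, the function $(e^{\Psi\circ\pi}/d)^\mu$ is strictly psh on $\pi^{-1}(\Int X_0)\cap\{d<d_1\}$.}

\lab{Proof of Corollary 3.2.} By compactness there is $\e>0$ such that
\[
L_W\Psi\ge\beta t^2+A(1+t)+2\e\qquad\text{whenever }0\le t\le|P_W\nabla\Psi|+\e .
\]
Let $g$ be a test function for $\Psi\circ\pi-\log d$, and put $\tau=|P_W\nabla g|$. Apply (3.1) to $f=g-\Psi\circ\pi$, for which $t\le\tau+|P_W\nabla\Psi|$.

If $\tau\le\e$, then $t$ is bounded, and $L_Wg\ge2\e-C_1\delta\ge\e$ once $d_1$ is small. If $\tau>\e$, then $1+t\le C_2\tau$. Since $\delta(1+t)\le2$, (3.1) gives $L_Wg\ge-C_3\tau^2$. With $\mu=C_3+1/\e$ we get $L_Wg+\mu\tau^2\ge\e$ in both cases. By (2.1), $L_We^{\mu g}\ge\mu\e e^{\mu g}$. \qed

\lab{Proof of Theorem 3.1.} Take $d_0$ so small that the balls of radius at most $4d_0$ centered within $d_0$ of $X_0$ are relatively compact, strongly convex normal balls. We identify a neighborhood of $x_0$ with its image in $X$. Put $\phi=e^{-f}$, so that $\phi\le d$ with equality at $x_0$. The constants below do not depend on $f$.

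\smallskip
{\sl Step 1. The nearest boundary point.} The domain of $\exp_{x_0}$ in $\Om$ is open and star-shaped. Hence some unit speed geodesic $\gamma:[0,\delta)\to\Om$ from $x_0$ cannot be extended, and so has no limit in $\Om$. Let $y_0\in X$ be the endpoint of $\pi\circ\gamma$. We identify the tangent spaces along $\pi\circ\gamma$ by parallel transport, and write $e$ for the unit tangent.

The map $\pi$ carries the ball of radius $\delta$ about $x_0$ isometrically onto a convex ball. Also $d(\gamma(\tau))\le\delta-\tau$. Letting $\tau\to\delta$ in the Lipschitz inequality for $d$, we get
\[
\phi(x)\le d(x)\le\dist(x,y_0)\quad\text{near }x_0, \tag{3.3}
\]
with equality at $x_0$. Thus $\nabla\phi(x_0)=-e$, and $\theta:=|P_We|=\delta t\le1$. Moreover
\[
L_Wf=t^2+\delta^{-1}L_W(-\phi). \tag{3.4}
\]
By (3.3), $\Hess\phi(x_0)\le C/\delta$. If $\theta\ge\theta_0/2$, this gives $L_Wf\ge-C\delta^{-2}\ge-C'\delta t^3$, and (3.1) holds. So assume $\theta<\theta_0/2$.

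\smallskip
{\sl Step 2. An inner barrier at $y_0$.} We may replace $\phi$ by $\phi-\e\dist(\cdot,x_0)^2$ and let $\e\to0$ at the end. Set $F(x,y)=\dist(x,y)-\phi(x)$. By (3.3), $F(\cdot,y_0)$ now has a non-degenerate minimum at $x_0$. So for $y$ near $y_0$, the function $F(\cdot,y)$ has a unique critical point $x(y)$ near $x_0$. This point is a minimum and depends smoothly on $y$. Put $\vf(y)=F(x(y),y)$. Then $\vf(y_0)=0$, $\nabla\vf(y_0)=e$, and
\[
\vf(y)+\phi(x)\le\dist(x,y)\quad\text{near }(x_0,y_0), \tag{3.5}
\]
with equality at $(x_0,y_0)$.

If $\vf(y)<0$, then $\dist(x(y),y)<d(x(y))$. The segment from $x(y)$ to $y$ therefore lifts to $\Om$, and its endpoint defines a continuous section $s(y)$. For $y=\pi\gamma(\tau)$ with $\tau$ near $\delta$ we have $x(y)=x_0$, so $\vf(y)<0$ and $s(y)=\gamma(\tau)$.

Suppose $s(y)$ had a cluster point as $y\to y_0$. The local section of $\pi$ through that point would agree with $s$ at points arbitrarily near $y_0$. It would then agree with $s$ on $U\cap\{\vf<0\}$, for a small neighborhood $U$ of $y_0$ making this set connected. So $\gamma$ would have a limit, which is false. Hence $(\vf,s)$ is an inner barrier, and $\vf$ is Levi convex at $y_0$.

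\smallskip
{\sl Step 3. A tangent plane at $y_0$.} Below, $A_1,A_2,\dots$ are constants which can be taken to be zero under (C). Let $v$ be an orthonormal basis of $W$. Some $W_1\in\GG_{y_0}$ has an orthonormal basis within $A_1\delta$ of $v$, and then $|P_{W_1}e|\le\theta+A_1\delta$. For small $d_0$ we can apply Lemma 2.4 to $W_1$. We obtain $W'\in\GG_{y_0}$, perpendicular to $e$, with an orthonormal basis $v'$ satisfying
\[
\|v'-v\|\le\delta\bigl(\kappa^{-1/2}t+A_2+C\delta(1+t)^2\bigr).
\]
Since $\delta(1+t)\le2$, it follows that $\|v'-v\|\le C\delta(1+t)$ and
\[
\|v'-v\|^2\le\delta^2\bigl(\kappa^{-1}t^2+A_3(1+t)+C\delta(1+t)^3\bigr). \tag{3.6}
\]

\smallskip
{\sl Step 4. Second variation.} Let $V_i$ be the field along $\pi\circ\gamma$ which interpolates linearly from $v_i$ to $v_i'$. Move $x_0$ and $y_0$ along the geodesics with velocities $v_i$ and $v_i'$. Their distance is at most the length of the curve obtained by exponentiating $V_i$. By (3.5) and the second variation formula,
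\[
\Hess\vf(v_i',v_i')+\Hess\phi(v_i,v_i)\le\frac{|v_i'-v_i|^2-\langle v_i'-v_i,e\rangle^2}{\delta}-\int_0^\delta\langle R(V_i,e)e,V_i\rangle .
\]
Now sum over $i$. Since $v_i'\perp e$, we have $\sum\langle v_i'-v_i,e\rangle^2=\theta^2=\delta^2t^2$.

The curvature terms contribute at most $C\delta$. Under (C) they contribute at most $C\delta^2(1+t)$, because the parallel translates of $W'$ lie in $\GG$, are perpendicular to $e$, and $\|V-v'\|\le C\delta(1+t)$.

The first order terms of $L_{W'}\vf+L_W\phi$ add up to $\langle b(W')-b(W),e\rangle$, which is at most $A_4\delta(1+t)$. Using (3.6) we obtain
\[
L_{W'}\vf+L_W\phi\le\delta\bigl((\kappa^{-1}-1)t^2+A_5(1+t)+C\delta(1+t)^3\bigr).
\]
By Step 2, $L_{W'}\vf\ge0$. Together with (3.4) this gives (3.1). \qed

\head{4. The Levi Problem for General Geometries.}

\lab{THEOREM 4.1. (The Levi Problem).} {\sl Let $X$ carry a geometry with $\kappa>0$, and let $\Om$ be a domain over $X$. Consider the conditions:

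(1) $\Om$ is pseudoconvex.

(2) $\Om$ is locally pseudoconvex.

(3) $\Om$ is Levi convex.

\noindent Then (1) implies (2), and (2) is equivalent to (3). Suppose in addition that $X$ is pseudoconvex, and that either $\kappa\ge\frac12$ or condition (C) holds. Then all three conditions are equivalent.}

\lab{COROLLARY 4.2.} {\sl Under the additional hypotheses of Theorem 4.1, the following are pseudoconvex: every covering space of $X$, every increasing union of pseudoconvex open subsets of $X$, and the interior of every intersection of such subsets.}

\lab{Proof of Corollary 4.2.} A covering space has no inner barriers, so it is Levi convex.

In the other two cases let $\Om_j$ be the given sets, and put $E_j=X\setminus\Om_j$ and $E=X\setminus\Om$. Let $\vf$ be an inner barrier for $\Om$ at $y$, and put $\vf_\e=\vf+\e\dist(\cdot,y)^2$. On a small closed ball $D$ about $y$, the only minimum point of $\vf_\e$ on $E\cap D$ is $y$. Either the $E_j$ decrease to $E$, or $E$ is the closure of their union. In both cases, along a suitable sequence of indices, minimum points $x_j$ of $\vf_\e$ on $E_j\cap D$ tend to $y$. Then $\vf_\e-\vf_\e(x_j)$ is an inner barrier for $\Om_j$ at $x_j$. By Lemma 2.6(a), $\vf_\e$ is Levi convex at $y$. Let $\e\to0$. \qed

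\medskip
The proof of the theorem requires two lemmas.

\lab{Lemma 4.3.} {\sl Let $v$ be a continuous psh function on $\Om$. Suppose that for every $c$ there is a continuous psh function $u_c$ on $\{v<c\}$ such that $\{v\le c-1\}\cap\{u_c\le a\}$ is compact for all $a$. Then $\Om$ has a continuous psh exhaustion.}

\lab{Proof.} On $\Om_j=\{v<j+2\}$ put $w_j=\max\{v-j,\,u_{j+2}-a_j\}$, and let $K_j=\{w_j\le0\}$. The set $\{w_j\le1\}$ is compact. By taking $a_j$ large we can make $\Int K_j$ contain any given compact subset of $\{v<j\}$. So we can arrange that $K_j\subset\Int K_{j+1}$ and $\bigcup K_j=\Om$. Choose open sets $U_j$ with $K_j\subset U_j\subset\subset\Om_{j-1}\cap\Int K_{j+1}$. Then $w_j\ge c_j>0$ on $\Om_j\setminus U_j$.

Put $f_0=0$, and define $f_j$ on $\Om_j$ by
\[
f_j=\max\{f_{j-1},C_jw_j\}\ \text{ on }U_j,\qquad f_j=C_jw_j\ \text{ on }\Om_j\setminus U_j,
\]
where $C_jc_j>\max\{j,\sup_{\overline U_j}f_{j-1}\}$. Each $f_j$ is continuous, non-negative and psh, and $f_j=f_{j-1}$ on $K_j$. Hence $f=\lim f_j$ is continuous and psh. On $U_{j+1}\setminus U_j$ we have $f=f_{j+1}\ge f_j\ge j$, so $f$ is an exhaustion. \qed

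\lab{Lemma 4.4.} {\sl Let $\psi$ be smooth and strictly psh near a compact set $X_0=\{\psi\le0\}$, and put $U=\{\psi<0\}$. Suppose (3.2) has a solution $\Psi$ on $X_0$. If $\Om$ is Levi convex, then $\pi^{-1}(U)$ has a continuous psh exhaustion.}

\lab{Proof.} By Corollary 3.2, for a large constant $N$ the function
\[
v=\max\bigl\{(e^{\Psi\circ\pi}/d)^\mu,\ N,\ -1/(\psi\circ\pi)\bigr\}
\]
is continuous and psh on $\pi^{-1}(U)$. We verify the hypothesis of Lemma 4.3 for it. The set $Z=\{v\le c\}$ is closed in $\Om$, and $d\ge6\e$ on $Z$ for some $0<\e<d_0/6$.

Choose a maximal $\e$-separated subset $\{x_i\}$ of $Z$. The balls $B(x_i,\e)$ cover $Z$, and the balls $B(x_i,6\e)$ are isometric to balls in $X$ centered in $X_0$. Hence each ball $B(x_i,2\e)$ meets a bounded number of the others. There are functions $\chi_i\ge0$, supported in these balls, with $\sum\chi_i=1$ near $Z$ and with uniform $C^2$ bounds on $Z$.

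Join $i$ to $j$ when $B(x_i,2\e)$ meets $B(x_j,2\e)$. Number the components of the resulting graph, and choose a base vertex in each. For $i$ in the $k$-th component, let $n_i$ be $k$ plus the graph distance from $i$ to the base vertex. Only finitely many $n_i$ lie below any given bound, and adjacent values differ by at most $1$. So $\eta=\sum n_i\chi_i$ is proper on $Z$, and its first and second derivatives are bounded there. For large $C$, the function $u_c=\eta+C\psi\circ\pi$ is psh on $\{v<c\}$ and proper on $Z$. \qed

\lab{Proof of Theorem 4.1.} (1)$\Rightarrow$(2). Let $u$ be a psh exhaustion of $\Om$, and let $U=\{\psi<0\}$ be a small ball, with $\psi=\dist(\cdot,y)^2-r^2$. Then $\max\{u,-1/(\psi\circ\pi)\}$ is a psh exhaustion of $\pi^{-1}(U)$.

\smallskip
(2)$\Rightarrow$(3). Let $(\vf,s)$ be an inner barrier at $y$, and let $u$ be a continuous psh exhaustion of $\pi^{-1}(U)$, where $y\in U$. Apply Theorem A.1 to $u\circ s+\dist(\cdot,y)^2$. We get a smooth psh function $f$ on the part of $\{\vf<0\}$ near $y$, with $f(x)\to\infty$ as $x\to y$. Set $f(y)=\infty$.

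Let $\vf_\e=\vf+\e\dist(\cdot,y)^2$, and let $D$ be a small closed ball about $y$ on which $\nabla\vf_\e\ne0$. The set $Z=D\cap\{\vf_\e\le0\}$ is compact, and $Z\setminus\{y\}\subset\{\vf<0\}$. The compact sets $Z\cap\{f\ge c\}$ shrink to $\{y\}$ as $c\to\infty$, and each contains points where $\vf_\e<0$. For large $c$, a minimum point $x_c$ of $\vf_\e$ on $Z\cap\{f\ge c\}$ is therefore interior to $Z$. Let $c\to\infty$ through regular values of $f$. By Lemma 2.6, $\vf_\e$ is Levi convex at $x_c$, and hence at $y$. Let $\e\to0$.

\smallskip
(3)$\Rightarrow$(2). Fix $A$ for a compact neighborhood of $y$, and put $\Psi=N\dist(\cdot,y)^2$. For large $N$ we have $|\nabla\Psi|\le2$ and $L_W\Psi\ge N$ on the closed ball of radius $1/N$. So (3.2) holds there if $N>4\beta+3A$. Apply Lemma 4.4 to this ball.

\smallskip
(3)$\Rightarrow$(1) under the additional hypotheses. Let $\psi\ge0$ be a smooth strictly psh exhaustion of $X$. Let $X_0=\{\psi\le c\}$, and suppose $L_W\psi\ge c_0>0$ there. We solve (3.2) on $X_0$.

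If $\kappa\ge\frac12$, then $\beta=0$. Take $\Psi=Ne^{\lambda\psi}$ with $\lambda=1+A^2/(2c_0)$, and write $\tau=|P_W\nabla\psi|$. By (2.1),
\[
L_W\Psi-A|P_W\nabla\Psi|\ \ge\ N\lambda e^{\lambda\psi}(c_0+\lambda\tau^2-A\tau)\ \ge\ Nc_0/2,
\]
which exceeds $A$ for large $N$. If (C) holds, then $A=0$, and $\Psi=\e\psi$ solves (3.2) for small $\e>0$.

By Lemma 4.4, each set $\{\psi\circ\pi<c\}$ has a continuous psh exhaustion. By Lemma 4.3 with $v=\psi\circ\pi$, so does $\Om$. Add $\psi\circ\pi$ to make it strict, and apply Theorem A.1. \qed

\head{5. The Levi Problem on Almost Complex Manifolds.}

Choose a hermitian metric on $(X,J)$ and let $\GG$ be the set of complex tangent lines. Put $d^cu=-du\circ J$. If $W$ is spanned by a unit vector $v$ and $Jv$, then
\[
dd^cu(v,Jv)=\tr_W\Hess u+du\bigl((\nabla_{Jv}J)v-(\nabla_vJ)Jv\bigr).
\]
The other two terms depend only on $W$, so the last one does too. It defines $b(W)$. For this geometry $L_Wu=dd^cu(v,Jv)$, so pseudoconvexity means $J$-pseudoconvexity. For a $J$-holomorphic disc $g(\zeta)$, $\zeta=\zeta_1+i\zeta_2$, one has $\Delta(u\circ g)=dd^cu(\partial_1g,J\partial_1g)$.

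We say that $\Om$ satisfies the {\bf continuity principle} if the following holds. Let $g_t:\overline{\mathbb D}\to\Om$, $0<t\le1$, be a continuous family of $J$-holomorphic discs such that $\pi\circ g_t$ converges uniformly as $t\to0$. If the boundaries $g_t(\partial\mathbb D)$ stay in a compact subset of $\Om$, then so do the discs.

We use the following existence theorem \cite{IR} (see \cite[Prop.~2.1]{Pl}). In local coordinates, for all small $v_0,v_1,v_2$ there is a $J$-holomorphic disc with $\partial_1^kg(0)=v_k$ for $k=0,1,2$. It can be chosen to depend in a $C^1$ manner on $(v_0,v_1,v_2)$.

\lab{Proof of Theorem 5.1.} Here $\kappa=\frac12$, so (1), (2) and (3) are equivalent by Theorem 4.1. The maximum principle shows that (1) implies (4).

Suppose (3) fails. Then there are an inner barrier $(\vf,s)$ at $y$, and a vector $v_1$ with $d\vf(v_1)=d\vf(Jv_1)=0$ and $dd^c\vf(v_1,Jv_1)<0$. Use coordinates centered at $y$, and consider a disc $g$ with data $(0,v_1,v_2)$. The function $\vf\circ g$ vanishes to first order at $0$ and has negative Laplacian there. Since $\partial_2g=J(g)\partial_1g$, at $0$ we have
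\[
\partial_1^2(\vf\circ g)=d\vf(v_2)+Q_1(v_1),\qquad
\partial_1\partial_2(\vf\circ g)=d\vf(Jv_2)+Q_2(v_1),
\]
with quadratic forms $Q_1,Q_2$. The covectors $d\vf$ and $d\vf\circ J$ are independent. So we can choose $v_2$ to make the Hessian of $\vf\circ g$ at $0$ a negative multiple of the identity. This property is preserved on replacing $(v_1,v_2)$ by $(\e v_1,\e^2v_2)$, so we may take the data small. Then $\vf\circ g\le-c|\zeta|^2$ near $0$.

Let $g_t$ be the disc with data $(-t\nabla\vf(y),v_1,v_2)$. The derivative $\partial_t(\vf\circ g_t)$ is negative near $(t,\zeta)=(0,0)$. Hence, for small $r$ and $t_0$, we have $\vf\circ g_t<0$ when $|\zeta|\le r$, $0\le t\le t_0$ and $(t,\zeta)\ne(0,0)$. The discs $s\circ g_t$, restricted to $|\zeta|\le r$, have their boundaries in a compact set. Their centers leave every compact set as $t\to0$. So (4) fails. \qed

\lab{COROLLARY 5.2.} {\sl Let $X$ be $J$-pseudoconvex and $E\subset X$ closed. Then $X\setminus E$ is $J$-pseudoconvex in each of the following cases.

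(a) $E$ is an almost complex submanifold of real codimension $2$.

(b) $\dim_\R X=4$, and each point of $E$ lies on a non-constant $J$-holomorphic disc contained in $E$.}

\medskip
Case (b) includes singular $J$-holomorphic curves and laminations by curves.

\lab{Proof.} Let $\vf$ be an inner barrier at $y\in E$, so that $\vf\ge0$ on $E$ near $y$. Let $W\perp\nabla\vf(y)$ be a complex line.

(a) We have $\nabla\vf(y)\perp T_yE$, and therefore $W\subset T_yE$. So $L_W\vf$ can be computed from $\vf|_E$, which has a minimum at $y$. Thus $L_W\vf\ge0$.

(b) Here $W$ is the only complex line perpendicular to $\nabla\vf(y)$. If $L_W\vf<0$, then by (2.1) the function $N\vf^2-\vf$ is strictly psh near $y$ for large $N$. On $E$ it has a local maximum at $y$. This is impossible on a non-constant disc. \qed

\head{6. The Levi Problem on Calibrated Manifolds.}

For the four calibrations of Theorem 6.1 we take $b=0$, and the structures are torsion-free. An open set $\Om\subset X$ satisfies the {\bf continuity principle for calibrated discs} if the following holds. Let $g_t:D\to X$, $0\le t\le1$, be a continuous family of $C^2$ calibrated embeddings of the closed unit $p$-ball. If $g_t(\partial D)\subset\Om$ for all $t$ and $g_1(D)\subset\Om$, then $g_0(D)\subset\Om$.

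\lab{Proof of Theorem 6.1.} By Proposition 2.3, $\kappa\ge\frac12$. So the first three conditions are equivalent by Theorem 4.1. Calibrated submanifolds are minimal, so a smooth psh exhaustion is subharmonic on them. Hence pseudoconvexity implies the continuity principle.

Suppose $\Om$ is not Levi convex. Then there are an inner barrier $\vf$ at $y$, with $e=\nabla\vf(y)$ of unit length, and a plane $W\in\GG_y$ perpendicular to $e$, with $\tr_W\Hess\vf=-2pc<0$. The polynomial
\[
q(x)=-\tfrac12\Hess\vf(x,x)-c|x|^2,\qquad x\in W,
\]
is harmonic. We construct discs which violate the continuity principle.

Take normal coordinates at $y$ and dilate them by $1/\e$. The rescaled structure differs from the flat one by $O(\e^2)$ in every $C^k$ norm on bounded sets. Let $D$ be the unit ball of $W$. The graph of a small $\sigma\in C^{2,\alpha}(D,W^\perp)$ is calibrated exactly when an equation $\mathcal F_\e(\sigma)=0$ holds, where $\mathcal F_\e$ takes values in a space $\mathcal Y$ of $C^{1,\alpha}$ sections described below. Here $\mathcal F_0(0)=0$, and $\mathcal F_\e-\mathcal F_0=O(\e^2)$ together with its differential. Let $\mathcal D$ be the linearization of $\mathcal F_0$ at $0$ (cf. McLean \cite{Mc}). We claim:

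\smallskip
(i) $\mathcal D$ has a bounded right inverse $\mathcal R$.

(ii) There is a homogeneous quadratic $h\in\ker\mathcal D$ with $\langle h,e\rangle=q$.

\smallskip
For (ii) we use the following fact. If a homogeneous polynomial $P$ is prime to $|x|^2$, then $q=P(\partial)f$ for some homogeneous harmonic polynomial $f$. Indeed, suppose a harmonic quadratic $q'$ is orthogonal to all such $P(\partial)f$ in the Fischer inner product. Then $|x|^2$ divides $Pq'$, so it divides $q'$, and $q'=0$. For (i) we use Schauder's estimates, and the fact that on a ball a closed $C^{1,\alpha}$ form has a $C^{2,\alpha}$ primitive depending on it linearly and boundedly \cite{CDK}.

\smallskip
{\sl Associative and Cayley cases.} Here $\GG_0$ has codimension $4=\dim W^\perp$ in the Grassmannian. Put $T=T_W\GG_0$. A local defining map for $\GG_0$ gives a square system, with $\mathcal Y=C^{1,\alpha}(D,T^\perp)$ and $\mathcal D\sigma=\pr_{T^\perp}(d\sigma)$. By (2.2), $\mathcal D^*\mathcal D=-(1-\kappa)\Delta$. Since the system is square, also $\mathcal D\mathcal D^*=-(1-\kappa)\Delta$. This gives (i). If $f$ is a harmonic cubic and $v_1$ is the first coordinate vector of $W$, then $h=\mathcal D^*\bigl(f\,\pr_{T^\perp}(e\otimes v_1)\bigr)$ lies in $\ker\mathcal D$. By (2.2), $\langle h,e\rangle=-(1-\kappa)\partial_1f$. This gives (ii).

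\smallskip
{\sl Special Lagrangian case.} The equation says that the K\"ahler form and the imaginary part of the holomorphic volume form pull back to zero \cite{Cal}. So $\mathcal Y$ consists of pairs of a closed $2$-form and a top-degree form. With $\sigma$ identified with a $1$-form $a$, we have $\mathcal Da=(da,\,d{*a})$ up to signs. To solve $\mathcal Da=(\omega_1,\omega_2)$, take a primitive of $\omega_1$ and correct it by an exact form, solving a Poisson equation. For (ii) take $h=J\nabla f$ with $f$ a harmonic cubic. If $e=Jv_1$, then $\langle h,e\rangle=\partial_1f$.

\smallskip
{\sl Coassociative case.} The equation says that the associative $3$-form pulls back to zero \cite{Cal}. So $\mathcal Y$ consists of closed $3$-forms. With $\sigma$ identified with a self-dual $2$-form $a$, we have $\mathcal Da=da$. Given a closed $3$-form, take a primitive $a_0$. Solve $(dd^*+d^*d)\nu=a_0^-$ for an anti-self-dual form $\nu$. Then $a=a_0-2dd^*\nu$ is a self-dual primitive, which gives (i). For (ii), choose coordinates in which $e$ corresponds to $dx_{12}+dx_{34}$. Use the complex structure on $W$ with K\"ahler form $dx_{12}-dx_{34}$. If $f$ is a harmonic quartic, then $dd^cf$ is closed and self-dual, and its $e$-component is $(\partial_1^2+\partial_2^2)f$.

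\smallskip
This proves the claim. Constants lie in $\ker\mathcal D$, so we may assume that every $\mathcal Rk$ vanishes at $0$. For small $\e$ and $0\le t\le1$, the contraction principle gives solutions of $\mathcal F_\e=0$ of the form
\[
\sigma_t=\e(h-te)+\mathcal Rk_t,\qquad\|k_t\|=O(\e^2),
\]
depending continuously on $t$. Let $g_t(x)=\exp_y\bigl(\e(x+\sigma_t(x))\bigr)$. By Taylor's formula and the choice of $q$,
\[
\vf(g_t(x))=\e^2\bigl(-c|x|^2-t+O(\e)\bigr).
\]
For small $\e$, all the boundaries $g_t(\partial D)$ and the whole disc $g_1(D)$ lie in $\{\vf<0\}\subset\Om$. But $g_0(0)=y\notin\Om$. \qed

\lab{COROLLARY 6.2.} {\sl Let $X$ be pseudoconvex for one of the geometries below. Then every locally pseudoconvex domain over $X$ is pseudoconvex.

(a) Any geometry modelled on the first five lines of Proposition 2.3, with no condition on torsion or curvature.

(b) Quaternionic $k$-planes on a hyperk\"ahler manifold.

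(c) Any constant family $\GG_0$ with $\kappa>0$ on $\R^n$.}

\lab{Proof.} In (a) we have $\kappa\ge\frac12$. In (c), condition (C) is clear. In (b), the K\"ahler identities give
\[
\langle R(v,e)e,v\rangle+\langle R(Iv,e)e,Iv\rangle=\langle R(v,Iv)Ie,e\rangle .
\]
The right side changes sign when $v$ is replaced by $Jv$, because $R(Jv,IJv)=-R(v,Iv)$. So the sum in (C) vanishes over each quaternionic line. Now apply Theorem 4.1. \qed

\head{7. A Counterexample in Quaternion-K\"ahler Geometry.}

Let $\GG$ be the family of quaternionic tangent lines, which is parallel and is calibrated by the fundamental $4$-form, and let $b=0$.

\lab{THEOREM 7.1.} {\sl There are a pseudoconvex quaternion-K\"ahler $8$-manifold $X$ and a closed totally geodesic submanifold $M\subset X$ such that $X\setminus M$ is locally pseudoconvex but has no continuous psh exhaustion.}

\lab{Proof.} Normalize the quaternionic hyperbolic plane $\HH H^2$ to have curvature in $[-4,-1]$. Let $\Gamma$ be a torsion-free cocompact lattice in ${\rm Sp}(1,1)\subset{\rm Sp}(2,1)$; such lattices exist by \cite{Bo}. Then $Y=\Gamma\backslash\HH H^2$ contains the compact totally geodesic $4$-manifold $M_0=\Gamma\backslash\HH H^1$. Let $r$ be the distance to $M_0$, and let $\varpi:Y\to M_0$ be the nearest point projection.

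\smallskip
{\sl Step 1. Two formulas.} We have $TY=H\oplus V$, where $V=\ker d\varpi$, and both summands are quaternionic lines. For a quaternionic line $W$, the projection $P_W$ commutes with the quaternionic structure. So its diagonal blocks are $a\cdot{\rm Id}_H$ and $(1-a)\cdot{\rm Id}_V$ for some $0\le a\le1$, and its off-diagonal block has norm $\sqrt{a(1-a)}$.

The Jacobi equation shows that $\Hess r$ equals $\tanh r$ on $H$, and equals $2\coth2r$ on the three directions of $V$ perpendicular to $\nabla r$. It also shows that $d\varpi|_H$ is $1/\cosh r$ times an isometry. In particular $r^2$ is convex. Since $6r\coth2r\ge3$,
\[
L_W(-\log r)\ \le\ -4a\,\frac{\tanh r}{r}-\frac{2(1-a)}{r^2}. \tag{7.1}
\]

In $\HH H^2$, reflection in a fibre of $\varpi$ is an isometry which commutes with $\varpi$ and acts as $-1$ on the tangent space of $\HH H^1$ at the base point. Hence $\nabla d\varpi$ vanishes on $H\times H$ and on $V\times V$. Reflection in $\HH H^1$ shows that its mixed part vanishes where $r=0$. So for any smooth function $w$ on an open subset of $M_0$, with $\tilde w=w\circ\varpi$, and for $r\le1$,
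\[
\Bigl|L_W\tilde w-a\,\frac{(\Delta w)\circ\varpi}{\cosh^2r}\Bigr|\ \le\ Cr\sqrt{a(1-a)}\,|\nabla\tilde w| . \tag{7.2}
\]

\smallskip
{\sl Step 2. The manifold.} Fix $m_0\in M_0$, and let $M'$ be the complement of a small closed ball about $m_0$. Points have zero capacity, so we can arrange that the first Dirichlet eigenvalue $\lambda$ of $M'$ is at most $1$. Let $w>0$ be the eigenfunction, so that $\Delta w=-\lambda w$ and $w=0$ on $\partial M'$.

Let $f$ be a multiple of the Green function with pole $m_0$, so that $\Delta f=1$ off $m_0$ and $f\to+\infty$ at $m_0$. Fix $c_0>\max_{\overline{M'}}f$. At points of $M_0$ we have $L_W(\tilde f+r^2)=a+8(1-a)>0$. So $\tilde f+r^2$ is strictly psh on a neighborhood of the compact set $\{f\le c_0\}\subset M_0$. Put $\psi=\tilde f+Nr^2$. For large $N$, the compact set $\{\psi\le c_0\}$ lies in that neighborhood, and $\psi$ is strictly psh there. Define
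\[
X=\{\psi<c_0\},\qquad M=X\cap M_0 .
\]
The exhaustion $1/(c_0-\psi)$ shows that $X$ is pseudoconvex.

\smallskip
{\sl Step 3. Local pseudoconvexity.} Let $\vf$ be an inner barrier for $X\setminus M$ at $y\in M$. Then $\vf|_M$ has a minimum at $y$, so $\nabla\vf(y)\perp T_yM$. The only quaternionic line perpendicular to $\nabla\vf(y)$ is $W=T_yM$, and $L_W\vf=\Delta(\vf|_M)(y)\ge0$. So $X\setminus M$ is Levi convex. By Theorem 4.1 it is locally pseudoconvex.

\smallskip
{\sl Step 4. No exhaustion.} Put $\Phi=-\log(r\tilde w)$ where $r>0$ and $\varpi\in M'$. Let $W$ be the quaternionic line perpendicular to $\nabla\Phi$, and put $\tau=|\nabla\log\tilde w|$. From $P_W\nabla\Phi=0$ we get $1-a=ar^2\tau^2$, and in particular $a>0$. By (2.1), (7.1) and (7.2),
\[
L_W\Phi\ \le\ a\Bigl(\lambda-4\,\frac{\tanh r}{r}+(1-2+Cr^2)\tau^2\Bigr).
\]
This is negative for $r\le r_0$, if $r_0$ is small. So $\Phi$ is Levi convex at no point with $r\le r_0$. We take $r_0$ so small that the compact set $Z=\{\varpi\in\overline{M'},\ r\le r_0\}$ lies in $X$.

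Suppose $X\setminus M$ has a continuous psh exhaustion $u$. After adding $\psi$ and applying Theorem A.1, we may assume $u$ is smooth. Let $c$ be a regular value of $u$ which exceeds its maximum on $Z\cap\{r=r_0\}$. The set $K=Z\cap(M\cup\{u\ge c\})$ is compact. Since $u\to\infty$ along $M$, the function $r\tilde w$ has a positive maximum on $K$. At a maximum point $x$ we have $0<r<r_0$ and $\varpi(x)\in M'$. Thus $x$ is a local minimum of $\Phi$ on $\{u\ge c\}$. By Lemma 2.6(b), $\Phi$ is Levi convex at $x$, a contradiction. \qed

\head{Appendix A. Smooth Approximation.}

For complex manifolds the next theorem is Richberg's \cite{Ri}, and for almost complex manifolds it is due to Pli\'s \cite{Pl}. We include a proof for the geometries of Definition 2.1. The local step uses the sup-convolution argument of Ishii \cite{Is} and Krylov's device of shaking the coefficients \cite{Kr}. The global step is Richberg's, as in \cite{GP,HLP2}.

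\lab{THEOREM A.1.} {\sl If $u$ is continuous and strictly psh on a manifold with a geometry, then there is a smooth strictly psh function $\tilde u$ with $u\le\tilde u\le u+1$.}

\lab{Proof.} We first work in a small chart. There the operators $L_W$ take the form
\[
L^a_xf=\sum_iD^2f\bigl(v^a_i(x),v^a_i(x)\bigr)+\ell^a(x)\cdot Df .
\]
The index $a$ runs over the orthonormal bases of planes in $\GG_0$, and the coefficients are Lipschitz in $x$, uniformly in $a$. Suppose $L^af\ge c>0$ for all test functions of $u$. On a smaller chart put
\[
u^\e(x)=\max_y\{u(y)-|x-y|^2/2\e\}.
\]
Then $u^\e\to u$ uniformly and $D^2u^\e\ge-I/\e$. The maximizers satisfy $|x-y|^2=o(\e)$ uniformly, because $u$ is continuous.

Let $u^\e$ be twice differentiable at $x$, with maximizer $y$. Let $q$ be its second order Taylor polynomial at $x$ plus $\eta|\cdot-x|^2$, with $\eta>0$. The quadratic polynomial $f(y')=\min_{x'}\{q(x')+|x'-y'|^2/2\e\}$ is a test function for $u$ at $y$. It satisfies
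\[
Df(y)=Dq(x)=\frac{y-x}{\e},\qquad D^2f(v',v')\le D^2q(v,v)+\frac{|v-v'|^2}{\e}
\]
for all $v,v'$. Let $|z-x|\le\e$. Take $v'=v_i^a(y)$ and $v=v^a_i(z)$, sum over $i$, and let $\eta\to0$. We get
\[
c\ \le\ (L^a_zu^\e)(x)+C(|x-y|+\e)^2/\e ,
\]
where $L^a_z$ has its coefficients frozen at $z$. So for small $\e$, $L^a_zu^\e\ge c/2$ almost everywhere on $B(z,\e)$. The singular part of $D^2u^\e$ is non-negative, so this also holds in the sense of distributions. Convolve with a mollifier supported in $B(0,\e)$ and evaluate at $z$. This gives smooth strictly psh functions which converge uniformly to $u$ on the smaller chart.

Now take locally finite covers by sets $U_i'\subset\subset U_i$, with each $\overline U_i$ in such a chart. Choose smooth $\chi_i$ with $|\chi_i|\le1$, equal to $1$ on $U_i'$ and to $-1$ near $\partial U_i$. For small $0<\e_i\le\frac12$, the function $u+\e_i\chi_i$ is strictly psh near $\overline U_i$. Approximate it there within $\e_i/4$ by a smooth strictly psh function $u_i$. Let $\tilde u$ be the regularized maximum of the $u_i$ with widths $\e_i/4$ \cite[I.5.18]{De}. Near $\partial U_i$ we have $u_i+\e_i/4<u<u_j-\e_j/4$ for some $j$, so $u_i$ does not contribute there. Hence $\tilde u$ is smooth, and $u\le\tilde u\le u+1$. The regularized maximum is convex, and its partial derivatives are non-negative with sum $1$. So $\tilde u$ is strictly psh. \qed

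\end{document}
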